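\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{defn}{Definition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\newtheorem{ex}{Example}
\newtheorem{ques}{Question}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\ind}{ind}

\begin{document}
\title[Poissonian Hardy sequences]{Poissonian Hardy sequences and an explicit case of the Berry--Tabor conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ belong to a Hardy field and grow more slowly than every power. We prove that if $f(n)$ is uniformly distributed modulo $1$, then all its local statistics are those of independent random points.

The same method proves the Berry--Tabor conjecture, for the level spacings and for correlations of every order, for an explicit class of integrable Schr\"odinger operators on the plane. One of them is $-\Delta+x^2+\log^2(1+y^2)$. No parameter is random and there is no exceptional set.

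We also decide which Hardy sequences of growth $O(n^{1/3})$ are Borel--Cantelli, and extend Kurzweil's theorem from $n\alpha$ to $\lfloor a(n)\rfloor\alpha$ for Hardy functions $a$ of growth up to $n^{4/3}$. When $a(n)=n^{1+o(1)}$ we find exactly which $\alpha$ give Poisson statistics.
\end{abstract}
\maketitle

\section{Set up}

Sequences $\{x_n\}$ are real and are read modulo $1$. We write $|A|$ for Lebesgue measure, $\|x\|$ for the distance to the nearest integer, $B(x,r)$ for a ball in $\R/\Z$, and $e(x)=e^{2\pi ix}$.

\begin{defn}[\cite{BC}]
A sequence is \emph{Borel--Cantelli} (BC) if $\limsup_n B(x_n,r_n)$ has full measure whenever $r_n$ decreases to $0$ and $\sum r_n=\infty$.
\end{defn}

Boshernitzan and Chaika showed that this property depends on how much of the circle is covered by $\bigcup_{n\le N}B(x_n,1/N)$. They conjectured that many smooth sequences have it, and named $n^{1/3}$, $n\log n$ and $(\log n)^2$. Behind their conjecture is the expectation that such sequences look like independent random points at the scale $1/N$.

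\begin{defn}
For real $N\ge1$ and bounded intervals $I_1,\dots,I_r$, let $R_N(t)$ be the number of $r$-tuples of distinct indices $n_i\le N$ with $x_{n_i}\in t+I_i/N+\Z$ for all $i$. The sequence is \emph{Poissonian} if, for all $r$ and all such intervals,
\[
\lim_{N\to\infty}\int_0^1R_N(t)\,dt=|I_1|\cdots|I_r|.
\]
\end{defn}

In other words, all correlation functions converge to those of a Poisson process. It follows that the normalized gaps have the limiting density $e^{-s}$ (see \cite[Appendix A]{KR}) and that $|\bigcup_{n\le N}B(x_n,s/N)|\to1-e^{-2s}$. A Poissonian sequence is uniformly distributed \cite{ALP}, and it is BC (Lemma~\ref{bc}).

Berry and Tabor \cite{BT} conjectured the same statistics for the energy levels of typical completely integrable systems. Sinai \cite{Si} and Major \cite{Maj} proved a Poisson law in a lattice point model with a random, non-smooth energy curve. For individual systems, pair correlation is known in several important cases \cite{EMM,Mar,KMW}. Kim, Marklof and Welsh \cite{KMW} point out that the full conjecture has not been established in a single example.

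The natural class of smooth sequences comes from Hardy fields, which are fields of germs at $+\infty$ closed under differentiation. A \emph{Hardy function} is a smooth function whose germ lies in such a field. Every function built from $x$ and real constants by arithmetic operations, $\exp$ and $\log$ is one. Boshernitzan \cite{Bo} proved that for a Hardy function of at most polynomial growth,
\begin{equation}\label{bosh}
f(n)\text{ is uniformly distributed}\iff \frac{|f(x)-p(x)|}{\log x}\to\infty\ \text{ for all }p\in\mathbb Q[x].
\end{equation}

We prove the following.
\begin{enumerate}
\item A Hardy sequence that grows more slowly than every power is Poissonian if and only if it is uniformly distributed (Theorem~\ref{hardy}).
\item The Berry--Tabor conjecture holds in full for $-\Delta+x^2+W(y)$, for every smooth even Hardy potential $W$ that grows faster than $\log y$ and more slowly than every power (Theorem~\ref{bt}).
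\item A Hardy sequence of growth $O(n^{1/3})$ is BC if and only if it grows at least as fast as a multiple of $\log n$ (Theorem~\ref{third}).
\item There are exact Diophantine criteria for $\lfloor a(n)\rfloor\alpha$ to be BC and to be Poissonian (Theorem~\ref{kurz}). For instance, $\lfloor n\log n\rfloor\sqrt2$ is Poissonian.
\end{enumerate}
We do not settle the conjecture of \cite{BC} for $n\log n$ itself.

The closest earlier result is that of Lutsko and Technau \cite{LT}, who proved that $\alpha(\log n)^A$ is Poissonian for $\alpha>0$ and $A>1$. For $\alpha n^\theta$, the pair correlation is known to be Poissonian when $0<\theta<43/117$ \cite{LST,RS}, and the correlation of order $r$ when $\theta$ is small in terms of $r$ \cite{LT2}. The BC property of $(\log n)^2$ and $n^{1/3}$ can already be deduced from these papers.

Our proof splits the sequence according to the integer part of $f(n)$. Each piece is locally an arithmetic progression, and we show that any fixed number of the pieces are positioned independently. Marklof and Str\"ombergsson \cite{MS} described $\log_b n$ by such a superposition of progressions. Finding a large derivative of a phase by means of a Vandermonde determinant is an idea used in \cite{TY,LT2}. The new point is that, after an exponential factor is removed, the derivative of $f^{-1}$ looks like a Gaussian on a suitable scale. This holds for the whole class in Theorem~\ref{hardy}. It also survives the Abel transform that leads from a potential to its eigenvalues.

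Section 2 treats Hardy sequences and contains the key lemma. Section 3 treats Schr\"odinger operators, and Section 4 integer parts.

We use these standard facts about Hardy functions \cite{Ro,Bo}. A Hardy field can be enlarged to contain $x$ and the logarithms of its positive elements. Its elements have limits in $[-\infty,\infty]$, so L'H\^opital's rule can be used in both directions. The inverse of a Hardy function tending to $\infty$ is a Hardy function. The \emph{index}
\[
\ind h=\lim \frac{xh'(x)}{h(x)}=\lim\frac{\log|h(x)|}{\log x}
\]
exists. If it is finite, then $h(ux)/h(x)\to u^{\ind h}$ locally uniformly in $u>0$. If in addition $h$ tends to $0$ or $\pm\infty$, then $\ind h'=\ind h-1$.

\section{Hardy sequences}

\begin{thm}\label{hardy}
Let $f$ be a Hardy function with $f(x)=O(x^\eps)$ for every $\eps>0$. The following are equivalent:
\begin{enumerate}
\item[(i)] $f(n)$ is Poissonian;
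\item[(ii)] $f(n)$ is uniformly distributed;
\item[(iii)] $|f(x)|/\log x\to\infty$.
\end{enumerate}
\end{thm}

\begin{ex}
The sequences $\log n\,\log\log\log n$, $\exp\sqrt{\log n}$ and $n^{1/\log\log n}$ are Poissonian.
\end{ex}

\begin{rem}
The growth hypothesis cannot be weakened to $O(x^\eps)$ for one fixed $\eps>0$. Take $x_n=n^{1/r}$ with $r\ge2$, and $I_1=\dots=I_r=I$. The perfect $r$th powers alone contribute $|I|+o(1)$ to $\int R_N$, which exceeds $|I|^r$ when $0<|I|<1$.
\end{rem}

\begin{thm}\label{third}
Let $f$ be a Hardy function with $f(x)=O(x^{1/3})$. Then $f(n)$ is BC if and only if $\lim|f(x)|/\log x>0$.
\end{thm}

Both proofs come later in this section. We first isolate the property of $f^{-1}$ that we need.

\begin{defn}\label{adm}
A smooth function $F$ with $F'>0$ on a half-line $(v_0,\infty)$ is \emph{admissible} if there are positive $K=K(v)$ and $\sigma=\sigma(v)$ such that, as $v\to\infty$,
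\[
K\to\infty,\qquad K\sigma\to0,\qquad v\sigma\to\infty,
\]
and
\[
G_v(u):=e^{-u/(K\sigma)}\,\frac{F'(v+u/\sigma)}{F'(v)}\longrightarrow e^{-u^2/2}
\]
with all derivatives, locally uniformly in $u\in\R$.
\end{defn}

Note that $K=o(v)$. The first two derivatives of $G_v$ at $0$ give $F''/F'\sim1/K$ and $F'''/F'\sim1/K^2$. Hence $vF''/F'\to\infty$, so $F'$ and $F$ outgrow every power. Also $(F'^2/F'')'\sim F'$, so $F\sim F'^2/F''$. We conclude that, locally uniformly in $t$,
\begin{equation}\label{basic}
\begin{gathered}
F(v)\sim KF'(v),\qquad v=F(v)^{o(1)},\\
F'(v+tK)\sim e^tF'(v),\qquad F(v+tK)\sim e^tF(v).
\end{gathered}
\end{equation}

\begin{lem}\label{inverse}
Let $f$ be a Hardy function of index $0$ with $f(x)/\log x\to\infty$. Then $F=f^{-1}$ is admissible with $K=F'/F''$, and $\log F'$ is eventually concave.
\end{lem}

\begin{proof}
At $v=f(x)$ we have $F/F'=xf'(x)$, which tends to $\infty$ and is $o(v)$. So $(F/F')'\to0$, that is, $F'/F''\sim F/F'$. Thus $K\to\infty$ and $K=o(v)$, whence $K'>0$ eventually and $K'\to0$.

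Put $g=\log F'$, so that $g'=1/K$ and $g''=-K'/K^2<0$. Let $\sigma=|g''|^{1/2}$. Then $(K\sigma)^2=K'\to0$. Both $g'$ and $1/v$ tend to $0$, and their ratio tends to $\infty$. L'H\^opital's rule therefore gives $v^2\sigma^2\to\infty$.

The function $g'$ and all its derivatives have finite index and tend to $0$. Hence $g^{(j)}=O(v^{2-j}\sigma^2)=o(\sigma^j)$ for $j\ge3$. Moreover $g^{(j)}(v+u/\sigma)\sim g^{(j)}(v)$ for bounded $u$, because $1/\sigma=o(v)$. It follows that
\[
\log G_v(u)=g(v+u/\sigma)-g(v)-g'(v)u/\sigma
\]
tends to $-u^2/2$ with all derivatives.
\end{proof}

The next two lemmas will be used again in Section 4.

\begin{lem}\label{det}
Let $I$ be a compact interval, and let $h(u)$ be $e^{-u^2/2}$, or $1/u$ with $0\notin I$. Fix $r\ge1$, and let $\tilde h$ be close enough to $h$ in $C^{2r}(I)$. If $u_1,\dots,u_r\in I$ have mutual distances at least $\delta\in(0,1]$, then for all real $c_1,\dots,c_r$,
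\[
\max_{0\le j<r}\Big|\sum_{i=1}^r c_i\tilde h^{(j)}(u_i)\Big|\gg_{r,I}\delta^{r^2}\max_i|c_i|.
\]
\end{lem}

\begin{proof}
Let $V=\prod_{i<k}(u_k-u_i)$. By row operations, $\det(\tilde h^{(j)}(u_i))/V$ is the determinant of the divided differences $\tilde h^{(j)}[u_1,\dots,u_i]$. It therefore depends continuously on $\tilde h\in C^{2r}(I)$, uniformly in the points. For $\tilde h=h$ it is a nonzero constant times $\prod e^{-u_i^2/2}$ or $\prod u_i^{-r}$, respectively. Hence $|\det(\tilde h^{(j)}(u_i))|\gg|V|\ge\delta^{r^2}$, and Cramer's rule finishes the proof.
\end{proof}

\begin{lem}\label{vdc}
Fix integers $1\le a\le b$. Let $\phi$ be a smooth real function on an interval of bounded length, depending on $T\to\infty$. Suppose that, uniformly on the interval,
\[
\max_{a\le j\le b+1}|\phi^{(j)}|\le T^{1+o(1)},\qquad \max_{a\le j\le b}|\phi^{(j)}|\ge T^{1-o(1)}.
\]
Then $|\int_Je(\phi)|\le T^{-1/b+o(1)}$, uniformly over subintervals $J$.
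\end{lem}

\begin{proof}
By the upper bound, $J$ can be cut into $T^{o(1)}$ intervals on each of which a single derivative $\phi^{(j)}$, with $a\le j\le b$, has size at least $T^{1-o(1)}$. If $j=1$, integrate by parts. If $j\ge2$, use van der Corput's lemma \cite[Chapter VIII]{St}: $|\phi^{(j)}|\ge\lambda$ implies $\int e(\phi)\ll_j\lambda^{-1/j}$.
\end{proof}

The \emph{discrepancy} of a probability measure $\nu$ on $(\R/\Z)^r$ is the supremum of $|\nu(B)-|B||$ over boxes $B$. By the Erd\H os--Tur\'an--Koksma inequality \cite{KN}, for every $H\ge1$ it is
\begin{equation}\label{etk}
\ll_r\frac1H+\sum_{\ell\in\Z^r,\ 0<\|\ell\|_\infty\le H}|\hat\nu(\ell)|.
\end{equation}
The following is the key lemma.

\begin{lem}\label{key}
Let $F$ be admissible, and fix $r$ and $C$. Let $k_1,\dots,k_r$ be distinct integers with $|k_i-v|\le CK(v)$. If $t$ is uniform in $[0,1]$, then the law of
\[
\big(F(k_1+t),\dots,F(k_r+t)\big)\bmod1
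\]
has discrepancy $O(v^{-r-1})$ as $v\to\infty$, uniformly in the $k_i$.
\end{lem}

\begin{proof}
Put $N=F(v)$ and $H=v^{r+1}$. By \eqref{basic}, the quantities $H$, $K$ and $1/\sigma$ are $N^{o(1)}$, and $F'(v)=N^{1-o(1)}$. For $0<\|\ell\|_\infty\le H$ let $\phi(t)=\sum\ell_iF(k_i+t)$. Set
\[
u_i=\sigma(k_i+t-v),\qquad c_i=\ell_i\,e^{(k_i+t-v)/K}.
\]
The definition of $G_v$ gives, for every $j\ge0$,
\begin{equation}\label{twist}
\Big(\frac d{dt}-\frac1K\Big)^j\phi'(t)=F'(v)\,\sigma^j\sum_ic_iG_v^{(j)}(u_i).
\end{equation}
For large $v$ the $u_i$ lie in $[-1,1]$, because $K\sigma\to0$. They are $\sigma$-separated, and $\max|c_i|\gg1$. By Lemma~\ref{det}, for each $t$ there is $j<r$ for which \eqref{twist} has size $\gg F'(v)\sigma^{r^2+r}=N^{1-o(1)}$. Hence $\max_{1\le j\le r}|\phi^{(j)}(t)|\ge N^{1-o(1)}$.

Formula \eqref{twist} also shows that $|\phi^{(j)}|\le N^{1+o(1)}$ for $1\le j\le r+1$. So $|\int_0^1e(\phi)|\le N^{-1/r+o(1)}$ by Lemma~\ref{vdc}. Now apply \eqref{etk}.
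\end{proof}

For $0<\eps<1$, define $R_{N,\eps}$ like $R_N$, but with all indices in $(\eps N,N]$.

\begin{lem}\label{tail}
Suppose that
\begin{equation}\label{trunc}
\int_0^1R_{N,\eps}(t)\,dt\to(1-\eps)^r|I_1|\cdots|I_r|
\end{equation}
for all $\eps$, $r$ and $I_1,\dots,I_r$. Then the sequence is Poissonian.
\end{lem}

\begin{proof}
Let $I$ be a bounded interval containing $0$ and all the $I_i$. Let $X_j(t)$ count the $n\in(2^{-j-1}N,2^{-j}N]$ with $x_n\in t+I/N+\Z$. Then $\int X_j\ll2^{-j}$. Replacing $I/N$ by $I/(2^{-j}N)$ can only increase $X_j$. So \eqref{trunc} with $\eps=1/2$ bounds every moment of $X_j$, uniformly in $j$ and $N$. Therefore
\[
\int X_j^r\le\Big(\int X_j\Big)^{1/2}\Big(\int X_j^{2r-1}\Big)^{1/2}\ll2^{-j/2}.
\]
For $\eps=2^{-J}$ we have
\[
0\le R_N-R_{N,\eps}\le r\Big(\sum_{j\ge J}X_j\Big)\Big(\sum_{j\ge0}X_j\Big)^{r-1}.
\]
By the inequalities of H\"older and Minkowski, the integral of the right side is $O(2^{-J/(2r)})$. Let $N\to\infty$ and then $J\to\infty$.
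\end{proof}

\begin{prop}\label{main}
If $F$ is admissible and $x_n=F^{-1}(n)+o(1/n)$, then $\{x_n\}$ is Poissonian.
\end{prop}

\begin{proof}
We verify \eqref{trunc}. Let $v=F^{-1}(N)$ and $K=K(v)$. By \eqref{basic},
\[
v':=F^{-1}(\eps N)=v+K(\log\eps+o(1)).
\]
Suppose that $n\asymp N$ and $x_n=k+t+s/N$, with $k\in\Z$, $t\in[0,1]$ and $s$ bounded. Then $|k-v|\ll K$, and \eqref{basic} gives
\begin{equation}\label{channel}
n=F(k+t)+p_k\,(s+o(1)),\qquad p_k=K^{-1}e^{(k-v)/K}\asymp K^{-1}.
\end{equation}
Conversely, \eqref{channel} with $|k-v|\ll K$ and $s$ bounded implies $x_n=k+t+(s+o(1))/N$. Since $p_k\to0$, for a given $t$ each $k$ accounts for at most one $n$. So distinct indices $n_i$ correspond to distinct integers $k_i$. The condition $\eps N<n\le N$ becomes $v'<k\le v$, apart from $O(1)$ values of $k$ at the two ends.

It follows that $R_{N,\eps}(t)$ lies between two counts of the following form. Each counts the tuples of distinct integers $k_i\in[v'+O(1),v+O(1)]$ such that
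\[
F(k_i+t)\in\Z-p_{k_i}I_i'\qquad(1\le i\le r),
\]
where $I_i'$ is $I_i$ enlarged or shrunk by $o(1)$. By Lemma~\ref{key}, for each tuple this happens on a set of $t$ of measure
\[
\prod_ip_{k_i}|I_i|+o(K^{-r}).
\]
There are $O(K^r)$ tuples. Adding the tuples with a repeated entry changes the sum of the main terms by $O(1/K)$. Finally,
\[
\sum_{v'<k\le v}p_k\to\int_{\log\eps}^0e^u\,du=1-\eps .
\]
This proves \eqref{trunc}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{hardy}]
That (i) implies (ii) is in \cite{ALP}, and (ii) implies (iii) by \eqref{bosh}. Assume (iii). Replacing $f$ by $-f$ if necessary, we may suppose $f>0$. Then $\ind f=0$, and (i) follows from Lemma~\ref{inverse} and Proposition~\ref{main}.
\end{proof}

We turn to the BC property. The covering argument in the next proof is that of Kurzweil \cite{Ku} and of \cite[Lemma 2]{BC}.

\begin{lem}\label{bc}
A uniformly distributed sequence is BC if
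\begin{equation}\label{pairs}
\#\{(m,n)\in(N/2,N]^2:\ \|x_m-x_n\|\le2/N\}=O(N).
\end{equation}
\end{lem}

\begin{proof}
Suppose it is not. Then there are $r_n\downarrow0$ with $\sum r_n=\infty$, and an index $n_0$, such that the complement $E$ of $\bigcup_{n\ge n_0}B(x_n,r_n)$ has positive measure. The functions $X_N=\sum_{N/2<n\le N}1_{B(x_n,1/N)}$ are bounded in $L^2$ by \eqref{pairs}. By uniform distribution they converge weakly to $1$. So $\int_EX_N\to|E|$, and Cauchy--Schwarz shows that $|E\cap\{X_N>0\}|$ is bounded below. Hence there is $\delta>0$ such that, for all large $N$, at least $\delta N$ of the balls $B(x_n,1/N)$ with $N/2<n\le N$ are pairwise disjoint and meet $E$.

Let $U_j=\bigcup_{n_0\le n\le2^j}B(x_n,r_n)$. Fix $s\ge1$ with $2^{2-s}\le\delta$, and take $N=2^{j+s}$. A ball that meets both $E$ and $U_j$ contains one of the at most $2^{j+1}$ boundary points of $U_j$. So at least $\delta N/2$ of our balls miss $U_j$, and for large $j$,
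\[
|U_{j+s}\setminus U_j|\ge\delta\min(Nr_N,1).
\]
The sum of the left side over $j$ is at most $s$. The sum of the right side diverges, by Cauchy condensation. This is a contradiction.
\end{proof}

\begin{lem}\label{curve}
Let $f\to\infty$ be a Hardy function whose index $\theta$ is finite, positive and not $1$. Put $M=f(N)$. If $0<k\le M$ and $0<\delta\le M/N$, then
\[
\#\{(m,n)\in(N/2,N]^2:|f(m)-f(n)-k|\le\delta\}\ll\frac{\delta N^2}M+N^{2/3}+\Big(\frac{MN}k\Big)^{1/2}.
\]
\end{lem}

\begin{proof}
Let $F=f^{-1}$ and $\phi(x)=F(f(x)+k)$. The pairs counted satisfy $|m-\phi(n)|\ll\delta N/M\le1$. With $h=F''/F'$ we have
\[
\phi''=\phi'\,f'\,\big(h(f+k)-h(f)\big),\qquad h'(v)\sim(1-1/\theta)v^{-2}.
\]
On $(N/2,N]$ we have $\phi'\asymp1$ and $f'\asymp M/N$. So $|\phi''|\asymp\lambda:=k/(MN)$. Van der Corput's second derivative test \cite[Theorem 2.2]{GK} gives
\[
\sum_{N/2<n\le N}e(\ell\phi(n))\ll N(\ell\lambda)^{1/2}+(\ell\lambda)^{-1/2}\qquad(\ell\ge1).
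\]
By the Erd\H os--Tur\'an inequality \cite{KN} with $\ell\le\lambda^{-1/3}$, the number of $n$ with $\|\phi(n)\|\le\eta$ is $O(\eta N+N\lambda^{1/3}+\lambda^{-1/2})$. Since $\lambda\le1/N$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{third}]
We may assume that $f\ge0$ eventually. Let $c=\lim f(x)/\log x=\lim xf'(x)$.

If $c=0$, then $n\|x_{n+1}-x_n\|\to0$, and such a sequence is not BC \cite[Corollary 4]{BC}. If $0<c<\infty$, the first $N$ terms are $O(1/N)$-dense, and such a sequence is BC \cite[Corollary 1]{BC}.

Let $c=\infty$. The sequence is uniformly distributed by \eqref{bosh}, so it is enough to prove \eqref{pairs}. If $\ind f=0$, this follows from Theorem~\ref{hardy}. Otherwise put $M=f(N)\ll N^{1/3}$. For large $N$, a pair $m>n$ counted in \eqref{pairs} has $|f(m)-f(n)-k|\le2/N$ for an integer $1\le k\le M$. By Lemma~\ref{curve} there are $O(N+MN^{2/3})=O(N)$ such pairs.
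\end{proof}

\section{Schr\"odinger operators}

Throughout this section, $W\in C^\infty(\R)$ is even and is a Hardy function with
\begin{equation}\label{W}
W(y)/\log y\to\infty,\qquad W(y)=O(y^\eps)\ \text{ for every }\eps>0\qquad(y\to+\infty).
\end{equation}
The operator
\[
H=-\Delta+x^2+W(y)\qquad\text{on }L^2(\R^2)
\]
has discrete spectrum $E_1\le E_2\le\cdots$, and its classical Hamiltonian is completely integrable. As usual, we unfold the spectrum with the Weyl volume:
\[
\mathcal V(E)=\frac1{(2\pi)^2}\big|\{(x,y,p,q):p^2+q^2+x^2+W(y)\le E\}\big|,\qquad \xi_i=\mathcal V(E_i).
\]

\begin{thm}\label{bt}
For all $r$ and all bounded intervals $I_1,\dots,I_r$,
\[
\lim_{T\to\infty}\frac1T\int_0^T\#\{(i_1,\dots,i_r)\text{ distinct}:\ \xi_{i_j}\in t+I_j\text{ for all }j\}\,dt=|I_1|\cdots|I_r|.
\]
Moreover, for every $s\ge0$,
\[
\lim_{n\to\infty}\frac1n\#\{i\le n:\ \xi_{i+1}-\xi_i>s\}=e^{-s}.
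\]
\end{thm}

\begin{ex}
The theorem applies to the real-analytic potential $x^2+\log^2(1+y^2)$. It also applies with $W(y)=\exp\sqrt{\log(2+y^2)}$.
\end{ex}

\begin{rem}
For most eigenvalues both quantum numbers are large, but one is much larger than the other. The proof depends on this imbalance. It does not reach polynomial potentials or compact manifolds.
\end{rem}

Let $\mu_1<\mu_2<\cdots$ be the eigenvalues of $-d^2/dy^2+W$. The spectrum of $H$ consists of the numbers $\mu_n+2j+1$ with $j\ge0$. For large $\mu$ let $Y(\mu)$ be the positive solution of $W(y)=\mu$, and put
\[
S(\mu)=\frac2\pi\int_0^{Y(\mu)}\sqrt{\mu-W(y)}\,dy .
\]
We do not need to know whether $S$ is a Hardy function.

\begin{lem}\label{abel}
The function $S$ is admissible.
\end{lem}

\begin{proof}
By Lemma~\ref{inverse}, $Y$ is admissible with $K=Y'/Y''$ and some $\sigma$, and $\log Y'$ is concave on a half-line $[v_0,\infty)$. Choose a smooth $\chi$ with $0\le\chi\le1$ that vanishes on $(-\infty,v_0]$ and equals $1$ on $[v_0+1,\infty)$. Put $Z=\chi Y'$. If $v_0$ is large enough, the substitution $t=\mu-W(y)$ gives
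\[
\pi S'(\mu)=\int_0^\infty Z(\mu-t)\,t^{-1/2}\,dt+\rho(\mu).
\]
Here $\rho$ comes from a fixed bounded range of $y$, so it is bounded, with all its derivatives, for large $\mu$.

Evaluate $K$ and $\sigma$ at $\mu$, and set $\Lambda=1/(K\sigma)$, which tends to $\infty$. Define
\[
G(u)=e^{-\Lambda u}\,\frac{Z(\mu+u/\sigma)}{Z(\mu)},\qquad \kappa(w)=\sqrt{\Lambda/\pi}\;e^{-\Lambda w}w^{-1/2}\,1_{w>0}.
\]
Then $\kappa$ is a probability density that concentrates at $0$, and
\begin{equation}\label{conv}
\frac{e^{-\Lambda u}\,\pi S'(\mu+u/\sigma)}{Z(\mu)\sqrt{\pi K}}=(G*\kappa)(u)+\frac{e^{-\Lambda u}\rho(\mu+u/\sigma)}{Z(\mu)\sqrt{\pi K}}.
\end{equation}
We know that $G\to e^{-u^2/2}$ locally with all derivatives. By concavity, $0\le G\le1$ on all of $\R$. Use a fixed smooth partition of unity to split $\kappa$ into a part supported in $[0,2]$ and a smooth part supported in $[1,\infty)$. The first part is an approximate identity. The second tends to $0$ in $L^1$ together with all its derivatives. Hence $G*\kappa\to e^{-u^2/2}$ locally with all derivatives.

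For bounded $u$, every derivative of the last term in \eqref{conv} is at most
\[
\mu^{O(1)}e^{-\Lambda u}/Z(\mu)\le\mu^{O(1)}/Z(\mu+u/\sigma).
\]
This tends to $0$, since $Z$ outgrows every power. Dividing \eqref{conv} by its value at $u=0$ shows that $S$ is admissible, with the same $K$ and $\sigma$.
\end{proof}

Next we need the Bohr--Sommerfeld rule with an error smaller than $1/K$. The argument is classical, but we include it because the potential is so flat.

\begin{lem}\label{bs}
We have $S(\mu_n)=n-\frac12+O(\mu_n^{-3/2})$.
\end{lem}

\begin{proof}
Write $\mu=\mu_n$, $Y=Y(\mu)$ and $Q=\mu-W$. Recall that $Y$ exceeds every fixed power of $\mu$. By \eqref{W} we have $yW'(y)\to\infty$, $\ind W'=-1$ and $\ind W''=-2$.

Let $\psi$ be the eigenfunction, with its sign chosen so that $\psi>0$ and $\psi'<0$ on $[Y,\infty)$. Define a continuous angle $\vartheta$ on $[0,Y)$ by
\[
\tan\vartheta=-\sqrt Q\,\psi/\psi',\qquad \vartheta(Y^-)=0 .
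\]
It satisfies
\begin{equation}\label{prufer}
-\vartheta'=\sqrt Q-\frac{Q'}{4Q}\sin2\vartheta .
\end{equation}
Since $\psi$ is even or odd and has $n-1$ zeros, $\vartheta(0)=n\pi/2$. So we must prove that
\begin{equation}\label{goal}
\vartheta(0)=\int_0^Y\sqrt Q+\frac\pi4+O(\mu^{-3/2}).
\end{equation}

\emph{Near the turning point.} Put $b=W'(Y)=Y^{-1+o(1)}$, $D=Y^{0.35}$, $\eta=Y^{-0.29}$ and $y_1=Y-D$. By Taylor's theorem,
\begin{equation}\label{lin}
b(Y-y-\eta)\le Q(y)\le b(Y-y+\eta)\qquad(|y-Y|\le D).
\end{equation}
Consider the angle defined like $\vartheta$, but with the constant $\sqrt{Q(y_1)}$ in place of $\sqrt Q$. It equals $\vartheta$ at $y_1$, and it lies in $(0,\pi/2)$ at $Y+D$. By Sturm comparison, its value at $y_1$ lies between the corresponding values for two explicit solutions. One has the lower coefficient in \eqref{lin} and Dirichlet data at $Y+D$. The other has the upper coefficient and Neumann data at $Y+D$.

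We have $b^{1/3}D=Y^{1/60+o(1)}$. So, for some $c>0$, these solutions are multiples of $\mathrm{Ai}(z)+O(e^{-Y^c})\mathrm{Bi}(z)$ with $z=b^{1/3}(y-Y\pm\eta)$. As $z\to+\infty$, with $\zeta=\frac23z^{3/2}$, one has \cite[Chapter 11]{Ol}
\[
\sqrt\pi\,z^{1/4}\mathrm{Ai}(-z)=\sin(\zeta+\tfrac\pi4)+O(\zeta^{-1}),\quad
-\sqrt\pi\,z^{-1/4}\mathrm{Ai}'(-z)=\cos(\zeta+\tfrac\pi4)+O(\zeta^{-1}),
\]
and the $k$th zero of $\mathrm{Ai}(-z)$ has $\zeta+\pi/4=k\pi+o(1)$. The same expressions formed with $\mathrm{Bi}$ are bounded. After decreasing $c$, both angles at $y_1$ are therefore $\frac23b^{1/2}D^{3/2}+\frac\pi4+O(Y^{-c})$. By \eqref{lin}, $\int_{y_1}^Y\sqrt Q=\frac23b^{1/2}D^{3/2}+O(Y^{-c})$. Thus
\begin{equation}\label{turn}
\vartheta(y_1)=\int_{y_1}^Y\sqrt Q+\frac\pi4+O(Y^{-c}).
\end{equation}

\emph{Away from the turning point.} Equation \eqref{prufer} gives
\[
\sqrt Q\sin2\vartheta=\tfrac12(\cos2\vartheta)'+\frac{Q'}{4Q}\sin^22\vartheta .
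\]
Insert this in the last term of \eqref{prufer} and integrate by parts, using $Q'(0)=0$. We obtain
\[
\vartheta(0)-\vartheta(y_1)-\int_0^{y_1}\sqrt Q\ \ll\ \frac{|Q'(y_1)|}{Q(y_1)^{3/2}}+\int_0^{y_1}\Big(\frac{|W''|}{Q^{3/2}}+\frac{W'^2}{Q^{5/2}}\Big).
\]
We split the range into three parts.
\begin{itemize}
\item On $[0,Y(\mu/2)]$ we have $Q\ge\mu/2$. Both $W''$ and $W'^2$ are integrable, so the contribution is $O(\mu^{-3/2})$.
\item On $[Y(\mu/2),Y/2]$ we have $Q(y)\ge W(2y)-W(y)\ge1$. The contribution is at most $Y(\mu/2)^{-1+o(1)}=O(\mu^{-3/2})$.
\item On $[Y/2,y_1]$ we have $Q\asymp b(Y-y)$. The contribution, with the boundary term, is $\ll Y^{-2+o(1)}b^{-3/2}D^{-1/2}+b^{-1/2}D^{-3/2}=Y^{-1/40+o(1)}$.
\end{itemize}
Together with \eqref{turn}, this proves \eqref{goal}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{bt}]
The function $F(v)=S(2v)+\frac12$ is admissible by Lemma~\ref{abel}. By Lemma~\ref{bs}, $F(\mu_n/2)=n+O(\mu_n^{-3/2})$. Since $F'\sim F/K$ and $K=o(v)$, it follows that
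\[
\mu_n/2=F^{-1}(n)+o(1/n).
\]
By Proposition~\ref{main}, the sequence $x_n=\mu_n/2$ is Poissonian.

Fix a large $E$ and put $N=S(E)$. Integrating over $(x,p)$ shows that $\mathcal V'=S/2$. By \eqref{basic}, $S(E+O(1))\sim N$. Let $\tau\in[E,E+2]$. The eigenvalues of $H$ within distance $1$ of $\tau$ are points of the sets $2x_n+1+2\Z$. Every such point with $\mu_n\le E-2$ occurs, and none with $\mu_n>E+3$ does. By Lemma~\ref{bs}, each of these two inequalities cuts the indices at $n=(1+o(1))N$. For these eigenvalues,
\[
\mathcal V(E_i)-\mathcal V(\tau)=(1+o(1))\,N\,\frac{E_i-\tau}2 .
\]
When $t=\mathcal V(\tau)$ is uniform in $[\mathcal V(E),\mathcal V(E+2)]$, the point $(\tau-1)/2$ has density $1+o(1)$ on $\R/\Z$. So the average of the count in the theorem over this range of $t$ lies between two integrals of the form $(1+o(1))\int R_{N'}$. In them $N'\sim N$, and the intervals $I_j$ are changed by $o(1)$. Hence this average tends to $|I_1|\cdots|I_r|$ as $E\to\infty$.

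In the same way, the eigenvalues in $(E,E+2]$ form one full period of the set $\{2x_n+1+2\Z:\mu_n\le E+1\}$. Their unfolded gaps therefore have the limiting density $e^{-s}$.

Finally, $\mathcal V(E+2)-\mathcal V(E)\sim N=o(\mathcal V(E))$, because $S(E-j)\sim S(E)$ for each fixed $j$. Summing over $E=2,4,6,\dots$ proves both assertions.
\end{proof}

\section{Integer parts}

Kurzweil \cite{Ku} proved that $n\alpha$ is BC if and only if $\liminf q\|q\alpha\|>0$. His criterion has an exact analogue for Hardy sequences.

\begin{thm}\label{kurz}
Let $a$ be a Hardy function with $a(x)/x\to\infty$ and $a(x)=O(x^{4/3})$. Let $\alpha\in\R$ and $x_n=\lfloor a(n)\rfloor\alpha$.
\begin{enumerate}
\item[(i)] The sequence is BC if and only if $\liminf_{q\to\infty}a(q)\|q\alpha\|>0$.
\item[(ii)] If $\ind a=1$, the sequence is Poissonian if and only if $a(q)\|q\alpha\|\to\infty$.
\end{enumerate}
\end{thm}

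\begin{ex}
The sequence $\lfloor n\log n\rfloor\alpha$ is Poissonian for every badly approximable $\alpha$. By Khintchine's theorem it fails to be BC for almost every $\alpha$, while $\lfloor n\log^2n\rfloor\alpha$ is Poissonian for almost every $\alpha$.
\end{ex}

\begin{ex}
By Roth's theorem, $\lfloor n^c\rfloor\alpha$ is BC for every real algebraic irrational $\alpha$ and every $1<c\le4/3$.
\end{ex}

\begin{rem}
The idea of obtaining Poisson statistics by thinning a rotation is due to Hauke \cite{Ha}, who used integers without small prime factors. Borda \cite{Bor} studies pair correlation for random thinnings.
\end{rem}

Write $M=a(N)$, $L=M/N$ and $\mathcal S=\{\lfloor a(n)\rfloor\}$. The following lemma takes the place of Lemma~\ref{key}.

\begin{lem}\label{member}
Let $\ind a=1$, and fix $r$ and $\eps>0$. Let $q_1,\dots,q_r$ be integers with mutual distances at least $M^{1-o(1)}$. Let $J$ be an interval with $J+q_i\subset[\eps M,2M]$ for all $i$. Then, uniformly,
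\[
\sum_{m\in J}\prod_{i=1}^r1_{\mathcal S}(m+q_i)=L^{-r}\big(|J|+o(M)\big).
\]
\end{lem}

\begin{proof}
Let $A=a^{-1}$. Then $A'$ tends to $0$ and has index $0$, so $\ind A^{(j)}=1-j$ for $j\ge1$. Hence $L=M^{o(1)}$, $M^2|A''(M)|=M^{1+o(1)}$, and $A''(Mu)/A''(M)\to1/u$ with all derivatives on $[\eps,2]$.

An integer $m\asymp M$ lies in $\mathcal S$ exactly when the fractional part of $-A(m)$ is less than $A(m+1)-A(m)$, which is $(1+o(1))/L$. By \eqref{etk} with $H=L^{r+1}$, it is enough to show that
\[
\sum_{m\in J}e(\phi(m))\ll M^{1-c},\qquad\phi(x)=\sum_i\ell_iA(x+q_i),\quad0<\|\ell\|_\infty\le H,
\]
for some $c=c(r)>0$. Euler summation gives
\[
\sum_{m\in J}e(\phi(m))=\int_Je(\phi(x))\,dx-\sum_{\nu\ne0}\frac1\nu\int_J\phi'(x)\,e(\phi(x)+\nu x)\,dx+O(1).
\]
By Lemma~\ref{det}, the function $u\mapsto\phi(Mu)+\nu Mu$ satisfies the hypotheses of Lemma~\ref{vdc} with $T=M$ and derivatives of orders $2$ to $r+1$. This is uniform in $\nu$. The supremum and the total variation of $\phi'$ are at most $M^{o(1)}$. So each integral above is at most $M^{1-1/(r+1)+o(1)}$. For $|\nu|>M$, integration by parts gives the bound $M^{o(1)}/|\nu|$ instead. Summing over $\nu$ proves the estimate.
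\end{proof}

\begin{proof}[Proof of Theorem~\ref{kurz}]
Let $\theta=\ind a\in[1,4/3]$.

\emph{Necessity.} For large $N$ and any $q\ge1$, the points $x_n$ with $n\le N$ lie within $a(N)\|q\alpha\|/q$ of $q^{-1}\Z$.

Suppose that the lower limit in (i) is $0$. Given a small $\eta>0$, take a large $q$ with $a(q)\|q\alpha\|\le\eta^3$, and put $N=\lceil q/\eta\rceil$. Then $a(N)\|q\alpha\|\le2\eta$, so $|\bigcup_{n\le N}B(x_n,1/N)|\le6\eta$. A sequence for which these measures have lower limit $0$ is not BC \cite[Theorem 2]{BC}.

Suppose next that $\theta=1$ and $a(q)\|q\alpha\|\le C$ for infinitely many $q$. Put $N=\eta q$ with $\eta=1/(20C)$. For large such $q$ the points lie within $1/(10q)$ of $q^{-1}\Z$. Then no two of them are at a distance between $\eta/(5N)$ and $4\eta/(5N)$. So the sequence is not Poissonian.

\emph{A lattice.} From now on assume the condition in (i). In particular $\alpha$ is irrational. By \eqref{bosh} and Weyl's criterion, $(a(n),\alpha a(n))$ is uniformly distributed in $(\R/\Z)^2$. Since $x_n=\alpha a(n)-\alpha(a(n)\bmod1)$, the sequence $x_n$ is uniformly distributed. The condition in (i) also shows that
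\begin{equation}\label{sep}
q\ne0,\quad\|q\alpha\|\ll1/N\qquad\Longrightarrow\qquad|q|\ge N^{1/\theta-o(1)}.
\end{equation}
Consider the lattice
\[
\Gamma=\{(q/M,\ N(q\alpha-p)):p,q\in\Z\},
\]
which has covolume $1/L$. Let $\lambda_1\le\lambda_2$ be its successive minima. For fixed $R$ and large $N$, the inequality $L\lambda_1\le R$ gives $0<q\le RN$ with $\|q\alpha\|\le R/M$. Such $q$ tend to $\infty$ with $N$ and satisfy $a(q)\|q\alpha\|\le R^{1+\theta}+o(1)$. By Minkowski's theorem, $\lambda_2\asymp1/(L\lambda_1)$. We conclude:
\begin{itemize}
\item under the condition in (i), $\lambda_2\ll1$, so any fixed bounded set contains $O(L)$ points of $\Gamma$;
\item under the condition in (ii), $\lambda_2\to0$, so $L^{-1}\sum_{\gamma\in\Gamma}\delta_\gamma$ converges vaguely to Lebesgue measure.
\end{itemize}

\emph{Sufficiency when $\theta>1$.} A pair $m>n$ counted in \eqref{pairs} determines an integer $q=\lfloor a(m)\rfloor-\lfloor a(n)\rfloor\in[1,M]$ with $\|q\alpha\|\le2/N$. There are $O(L)$ such $q$. By \eqref{sep}, they are at distance at least $q_0=N^{3/4-o(1)}$ from each other and from $0$. Apply Lemma~\ref{curve} with $f=a$, $k=q$ and $\delta=1$. The number of pairs is
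\[
\ll L\Big(\frac NL+N^{2/3}\Big)+\sum_{1\le i\ll L}\Big(\frac{MN}{iq_0}\Big)^{1/2}\ll N+\frac M{\sqrt{q_0}}\ll N,
\]
because $M\ll N^{4/3}$. So the sequence is BC by Lemma~\ref{bc}.

\emph{Sufficiency when $\theta=1$.} The case $r=1$ of \eqref{trunc} is trivial, so let $r\ge2$. Describe a tuple counted by $R_{N,\eps}$ by $m=\lfloor a(n_1)\rfloor$ and the differences $q_i=\lfloor a(n_i)\rfloor-m$. These give distinct points $\gamma_i=(u_i,s_i)\in\Gamma$ with $u_i=q_i/M$ and $s_i$ bounded, where $\gamma_1=0$. Put
\[
\Phi(s_2,\dots,s_r)=\Big|\bigcap_{i=1}^r(I_i-s_i)\Big|,\qquad\Psi(u_2,\dots,u_r)=\Big|\bigcap_{i=1}^r\big((\eps,1]-u_i\big)\Big|.
\]
Both functions are continuous and compactly supported, with integrals $\prod|I_i|$ and $(1-\eps)^r$.

Each tuple contributes $\Phi/N$ to $\int R_{N,\eps}$. By \eqref{sep} and Lemma~\ref{member}, the number of $m$ that occur with given $\gamma_2,\dots,\gamma_r$ is $L^{-r}M(\Psi+o(1))$. There are $O(L^{r-1})$ relevant choices of the $\gamma_i$, and $O(L^{r-2})$ further choices if repetitions are allowed. Hence
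\[
\int_0^1R_{N,\eps}(t)\,dt=L^{1-r}\sum_{\gamma_2,\dots,\gamma_r\in\Gamma}\Phi(s_2,\dots,s_r)\,\Psi(u_2,\dots,u_r)+o(1).
\]
Under the condition in (i), the right side is bounded. Taking $r=2$, $\eps=1/2$ and $I_1=I_2=[-2,2]$ gives \eqref{pairs}, so the sequence is BC. Under the condition in (ii), the right side tends to $(1-\eps)^r\prod|I_i|$, and Lemma~\ref{tail} shows that the sequence is Poissonian.
\end{proof}

In all our Poisson limits the number of superposed pieces, $K$ or $L$, is $N^{o(1)}$. When it is a fixed power of $N$, the method reaches only finitely many correlations at best.

\begin{ques}
Is $n\log n$ BC? Does $n^\theta$ have an exponential gap distribution for some fixed $\theta>0$?
\end{ques}

\end{document}
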